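# The relative Andrews–Curtis conjecture is false

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct finite 2-complexes that are simple homotopy equivalent relative to a common subcomplex but are not related by any 3-deformation fixing that subcomplex. This happens, with infinitely many classes, even when the inclusion of the subcomplex is itself a simple homotopy equivalence. We also find virtually free groups that violate the generalized Andrews–Curtis conjecture of Borovik, Lubotzky and Myasnikov. The obstructions come from word maps on $SU(2)$ and survive arbitrary stabilization.

## 1. Introduction

All complexes are finite and connected. A *3-deformation* is a finite sequence of elementary expansions and collapses involving cells of dimension at most 3. It is *rel* $K_0$ if it never removes a cell of the subcomplex $K_0$. The stable Andrews–Curtis conjecture [AC] has three standard forms; see [HM1, §4.1] and [HM2, §2.3].

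- **(AC)** Every contractible 2-complex 3-deforms to a point.
- **(AC′)** Simple homotopy equivalent 2-complexes 3-deform to each other.
- **(rel AC′)** If a simple homotopy equivalence $K\to L$ of 2-complexes is the identity on a common subcomplex $K_0$, then $K$ 3-deforms to $L$ rel $K_0$.

We disprove (rel AC′). Our first theorem does so in the case closest to (AC), where one of the two complexes is $K_0$ itself. For $K_0$ a point, this case is exactly (AC). We write $[u,v]=u^{-1}v^{-1}uv$ and $u^v=v^{-1}uv$.

**Theorem A.** *Let $K_0$ be the complex of $\langle a\mid a^3\rangle$. Define an endomorphism $\sigma$ of the free group on $a,x$ by*
$$\sigma(a)=a,\qquad \sigma(x)=x\,[axa^{-1},\,a^2xa^{-2}]^{-1}.$$
*For $m\ge0$, let $L_m$ be the complex of $\langle a,x\mid a^3,\ \sigma^m(x)\rangle$. Each inclusion $K_0\subset L_m$ is a simple homotopy equivalence. No two of the $L_m$ are related by a 3-deformation rel $K_0$. In particular, $L_1$ does not 3-deform to $K_0$ rel $K_0$.*

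Passing to the kernel of the retraction onto $\mathbb Z/3$ turns $L_1$ into the classical presentation of the trivial group
$$\langle x,y,z\mid x=[y,z],\ y=[z,x],\ z=[x,y]\rangle. \tag{1}$$
Theorem A says that (1) cannot be trivialized by stable Andrews–Curtis moves performed equivariantly for its cyclic symmetry. This holds although its equivariant Whitehead torsion vanishes.

Our second counterexample has a short, independent proof.

**Theorem B.** *There are a 2-complex $K_0$ and simply connected complexes $K,L$, each obtained by attaching one 2-cell to $K_0$, with the following properties. Some simple homotopy equivalence $K\to L$ is the identity on $K_0$, but $K$ does not 3-deform to $L$ rel $K_0$.*

*One can take $K_0$ to be acyclic with virtually free fundamental group. Alternatively, one can take it to be aspherical with hyperbolic fundamental group.*

Borovik, Lubotzky and Myasnikov [BLM] say that a group satisfies the *generalized Andrews–Curtis conjecture* if two normally generating $k$-tuples, $k\ge2$, are Andrews–Curtis equivalent whenever their images in the abelianization are. They pose the problem of finding a group that does not.

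**Corollary C.** *For every $k\ge2$, some finitely generated virtually free group has two normally generating $k$-tuples that have the same image in the abelianization and are not Andrews–Curtis equivalent. The same is true of some torsion-free hyperbolic group.*

The next consequence shows that the trading of 1-handles for 3-handles in the proof of the $s$-cobordism theorem cannot be avoided.

**Corollary D.** *Let $V$ be a closed smooth manifold of dimension at least 5 with $\pi_1V=\mathbb Z/3$. Then $V\times[0,1]$ has infinitely many handle decompositions on $V\times0$, each with one 1-handle and one 2-handle, no two of which are related by isotopies, handle slides, and births and deaths of $(1,2)$-pairs.*

**Previous results.** Wall [Wa] proved the analogue of (rel AC′) for $n$-complexes and $(n+1)$-deformations when $n\ge3$. In dimension two, the known negative results restrict the allowed moves.

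- Barmak [Ba] found presentations with simple homotopy equivalent complexes that are inequivalent when stabilization is forbidden.
- Bagherifard and Eftekhary [BE] showed that an analogue of (AC) for 3-manifolds with boundary fails. Their obstruction depends on the 3-manifold and is not an invariant of presentations.

Several natural sources of obstructions are known to fail. These include finite groups [BLM], soluble groups [Gu] and unitary topological field theories [KKN]. In the positive direction, thickenable balanced presentations of the trivial group satisfy even the unstable conjecture [La].

To our knowledge, Theorems A and B are the first counterexamples to any of the three forms above. **We do not settle (AC) or (AC′).** Our invariants require the relators of $K_0$ to stay fixed, although these relators may be used freely to rewrite the others.

**Sources of the method.** The use of degrees of word maps on compact groups goes back to Gerstenhaber and Rothaus [GR]. Howie [Ho] used circle-equivariant word maps on $SU(2)$. Counting $SU(2)$ representations with a correction from the reducible ones is familiar from Casson–Lin theory [Li]. Lemma 4.1 is a form of the circle-equivariant degree (compare [DGJM]), and we prove the version we need.

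## 2. Presentations over a group

A *presentation over* a group $\Gamma$ has the form
$$P=\langle\Gamma,x_1,\dots,x_n\mid r_1,\dots,r_m\rangle,\qquad r_k\in\Gamma*F_n.$$
It presents the quotient $\pi(P)$ of $\Gamma*F_n$ by the normal closure of the $r_k$. Two such presentations are *equivalent* if they are related by the following moves and their inverses.

- **(M1)** Permute the relators, or replace $r_k$ by $r_k^{-1}$, by $r_kr_l$ with $l\ne k$, or by $ur_ku^{-1}$ with $u\in\Gamma*F_n$.
- **(M2)** Permute the generators, or substitute $x_i^{-1}$ or $x_iu$ for $x_i$ in all relators. Here $u$ is another generator or an element of $\Gamma$.
- **(M3)** Add a generator $x_{n+1}$ and the relator $x_{n+1}$.

Let $\Gamma=\pi_1K_0$. A 2-complex $K\supset K_0$ determines a presentation $P(K)$ over $\Gamma$, after we extend a maximal tree of $K_0$ to one of $K$. Its equivalence class does not depend on the choices. The next lemma is the relative form of a theorem of Wright [Wr]; see also [HM1, §2]. We recall the argument.

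**Lemma 2.1.** *If $K$ 3-deforms to $L$ rel $K_0$, then $P(K)$ and $P(L)$ are equivalent.*

*Proof.* Expansions of dimension at most 2 preserve the equivalence class. A deformation can be reordered so that the expansions come first, in increasing dimension, and the collapses follow, in decreasing dimension. So we may assume $K\nearrow X\searrow L$, with all steps of dimension 3. We induct on the number of 3-cells.

Let $(f_1,e_1),\dots,(f_k,e_k)$ be the pairs of 2- and 3-cells added to $K$, in order. Let $(g,e_j)$ be the first pair removed in $X\searrow L$, and let $X'$ be the result of removing it. No 3-cell other than $e_j$ meets $g$. Hence either $g=f_j$ or $g$ is a cell of $K$ outside $K_0$.

In the first case $K\nearrow X'\searrow L$, and induction applies.

In the second case put $Y=K\setminus g$ and $K'=Y\cup f_j$. Then $K'\nearrow X'\searrow L$. The boundary of $e_j$ gives a free homotopy between the attaching loops of $g$ and $f_j^{\pm1}$. This homotopy lies in $Y\cup\bigcup_{i<j}(f_i\cup e_i)$, which collapses to $Y$. So the two relators are conjugate, up to inversion, modulo the relators of $Y$. Thus $P(K)$ and $P(K')$ are related by moves (M1), and induction applies to $K'$. ∎

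From now on, $G=SU(2)$ is the group of unit quaternions.

## 3. Proof of Theorem B and Corollary C

Let $\Lambda\subset G$ be the binary icosahedral group. It is perfect, and its only proper nontrivial normal subgroup is $\{\pm1\}$. It has the balanced presentation $\langle s,t\mid (st)^2=s^3=t^5\rangle$, whose complex is therefore acyclic. Let $K_0$ be the wedge of two copies of this complex, so that $\Gamma=\Lambda*\Lambda$.

Choose $g$ in the first factor, of order 5 and with real part $\cos(2\pi/5)$. Choose $h$ in the second factor, of order 3. Let $K$ and $L$ be obtained from $K_0$ by attaching a 2-cell along $gh$ and $g^2h$ respectively. Either relation kills both $g$ and $h$, since their orders are coprime. Hence $K$ and $L$ are simply connected.

### The simple homotopy equivalence

Since $L$ is simply connected, the inclusion $K_0\subset L$ extends to a map $f:K\to L$. Since $H_1(K_0)=0$, the map
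$$\pi_2(L)=H_2(L)\to H_2(L,K_0)=\mathbb Z$$
is onto. We may therefore modify $f$ on the added cell so that it induces an isomorphism $H_2(K,K_0)\to H_2(L,K_0)$. By the five lemma and Whitehead's theorem, $f$ is a homotopy equivalence. It is simple because $\mathrm{Wh}(1)=0$.

### The invariant

Regard $\mathbb{RP}^2$ as the set of unit pure quaternions $v$ up to sign. Let $\rho_v:\Gamma\to G$ be the inclusion on the first factor and $y\mapsto vyv^{-1}$ on the second.

Let $P$ be a presentation over $\Gamma$ with $n$ generators, $n+1$ relators and $\pi(P)=1$. Evaluate its relators using $\rho_v$ and arbitrary values of the generators in $G$. This gives a map
$$F_P:X=\mathbb{RP}^2\times G^n\longrightarrow G^{n+1}.$$
It misses the centre $Z=\{\pm1\}^{n+1}$, since a point of $F_P^{-1}(Z)$ would give a nontrivial homomorphism $\pi(P)\to G/\{\pm1\}$.

Put $Y=G^{n+1}\setminus Z$. For the rest of this section homology has coefficients in $\mathbb F_2$. Define $\mu(P)=0$ if the class
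$$(F_P)_*[X]\in H_{3n+2}(Y)$$
is zero, and $\mu(P)=1$ otherwise.

**Proposition 3.1.** *The number $\mu(P)$ is invariant under (M1)–(M3).*

*Proof.* Permuting, inverting or multiplying relators composes $F_P$ with a homeomorphism of $Y$. A move (M2) precomposes it with a homeomorphism of $X$.

Conjugating $r_k$ by a word $u$ replaces $F_P$ by $\alpha\circ(u,F_P)$. Here $u:X\to G$ is the value of the word, and $\alpha:G\times Y\to Y$ is conjugation in the $k$th coordinate. Removing finitely many points from $G^{n+1}$ does not change its homology in degree $3n-1$, so $H_{3n-1}(Y)=0$. By the Künneth formula, the projection
$$H_{3n+2}(G\times Y)\to H_{3n+2}(Y)$$
is an isomorphism. Thus $(u,F_P)_*[X]=(1,F_P)_*[X]$. Applying $\alpha_*$ shows that the class is unchanged.

The move (M3) replaces $F_P$ by $F_P\times\mathrm{id}_G$. By Lefschetz duality, $\mu(P)=1$ exactly when $F_P$ has odd intersection number with some arc joining two points of $Z$. The group $H_1(G^{n+2},Z\times\{\pm1\})$ is spanned by arcs of two kinds:

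- arcs $\gamma\times\{\pm1\}$, where $\gamma$ has its endpoints in $Z$;
- arcs $\{z\}\times\gamma'$, where $z\in Z$.

An arc of the first kind has the same intersection number with $F_P\times\mathrm{id}$ as $\gamma$ has with $F_P$. An arc of the second kind misses the image. So $\mu$ is unchanged. ∎

### The computation

For $K$ and $L$ we have $n=0$, and the map is $v\mapsto k\,vhv^{-1}$, with $k=g$ and $k=g^2$ respectively. The conjugacy class of $h$ in $G$ is the 2-sphere $S=\{y:\operatorname{Re}y=-1/2\}$.

The map $v\mapsto vhv^{-1}$ from $\mathbb{RP}^2$ to $S$ has mod 2 degree one. Indeed, if $e$ is the unit axis of $h$, each unit vector $e'\ne-e$ is the image of $e$ under exactly one half-turn, namely the one with axis $e+e'$.

So $\mu=1$ exactly when the sphere
$$kS=\{y:\operatorname{Re}(k^{-1}y)=-1/2\}$$
separates $1$ from $-1$. This happens exactly when $|\operatorname{Re}k|>1/2$. Since
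$$|\cos(2\pi/5)|<\tfrac12<|\cos(4\pi/5)|,$$
we get $\mu(P(K))=0$ and $\mu(P(L))=1$. With Lemma 2.1, this proves Theorem B for the acyclic complex $K_0$.

### An aspherical subcomplex

Write $\Gamma=F/N$, with $F$ free on $y_1,\dots,y_4$. Let $R_1,R_2\in F$ represent $gh$ and $g^2h$. Let $H_1,H_2$ be their normal closures, and let $H_3=[F,F]$. Since $NH_j=F$ for each $j$, there are nontrivial words $c_{ij}\in N\cap y_iH_j$. Choose also a nontrivial word $b\in N\cap H_1\cap H_2\cap H_3$.

Define $\Gamma'$ by generators $y_1,\dots,y_4,p$ and thirteen relators of the form
$$c\,p^{e_1}b\,p^{e_2}\cdots b\,p^{e_{20}}.$$
Twelve of them have $c=c_{ij}$ and $\sum e_l=0$. The last has $c=b$ and $\sum e_l=1$. In each relator use ten positive and ten negative exponents. Take all 260 absolute values to be distinct and of the form $d+\text{constant}$, with $d$ large.

A complete $p$-syllable determines its position in the relators. So a piece meets at most two $p$-syllables and has length at most $2d+O(1)$. Thus the presentation satisfies $C'(1/6)$, and no relator is a proper power. Its complex is therefore aspherical, and $\Gamma'$ is torsion-free and hyperbolic.

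Killing any $H_j$ kills $b$, then $p$, then all the $y_i$. Hence $\Gamma'$ is perfect and is normally generated by each of $R_1,R_2$. Attaching cells along $R_1$ and $R_2$ therefore gives complexes that are simple homotopy equivalent relative to the complex of $\Gamma'$, by the argument above.

Sending $p$ to $1$ gives a homomorphism $\Gamma'\to\Gamma$. It carries equivalent presentations over $\Gamma'$ to equivalent presentations over $\Gamma$. So $\langle\Gamma'\mid R_1\rangle$ and $\langle\Gamma'\mid R_2\rangle$ are inequivalent. This completes the proof of Theorem B. ∎

*Proof of Corollary C.* In the virtually free group $\Gamma*F_{k-1}$, take the tuples
$$(gh,x_1,\dots,x_{k-1})\qquad\text{and}\qquad(g^2h,x_1,\dots,x_{k-1}).$$
Both normally generate the group, and they have the same image in the abelianization. Andrews–Curtis moves on these tuples are compositions of moves (M1), so $\mu$ distinguishes them. The same argument applies to $\Gamma'*F_{k-1}$, using $R_1$ and $R_2$. ∎

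## 4. Counting circle orbits

We now turn to Theorem A. Write elements of $G$ as $z+w\mathbf j$ with $z,w\in\mathbb C$, and let $T=\{w=0\}$. The circle acts on $G$ by the automorphisms
$$R_\psi(z+w\mathbf j)=z+e^{\mathbf i\psi}w\mathbf j .$$
The map $R_\psi$ is conjugation by $e^{\mathbf i\psi/2}$. The diagonal action on $M=G^n$ has fixed set $T^n$ and is free elsewhere. Near $T^n$ we use the coordinates $(\arg z,w)$, with $w\in\mathbb C^n$, and we orient $M$ by them. This is the product orientation.

A *family* over a compact oriented manifold $B$ is a smooth equivariant map $F:B\times M\to M$. It restricts to a map $F^0:B\times T^n\to T^n$. Along $B\times T^n$, its derivative in the $w$-directions is a complex $n\times n$ matrix $J$. Put $D=\det J$.

We call $F^{-1}(1)$ the *zero set*. Regular preimages are oriented by the rule "kernel first, then target".

A family over a 1-manifold $B$ is *admissible* if the following conditions hold.

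1. The point $1$ is a regular value of $F^0$ and of its restriction to $\partial B\times T^n$.
2. The function $D$ does not vanish on the oriented 1-manifold $Z^0=(F^0)^{-1}(1)$.
3. All zeros over $\partial B$ are fixed points.

For an admissible family, define
$$\omega(F)=\frac1{2\pi}\int_{Z^0}d\arg D.$$

The map $F$ is a submersion along $Z^0$, so the zero set coincides with $Z^0$ near $Z^0$. The remaining zeros form a compact set in the free part, over the interior of $B$. Near that set, $F$ is a section of a vector bundle with fibre $\mathbb R^n\oplus\mathbb C^n$ over the $3n$-dimensional orbit space.

After a small perturbation of this section, the free zeros form finitely many transverse orbits. Give an orbit the sign $+1$ if its preimage orientation agrees with the direction of the action, and $-1$ otherwise. Let $c(F)$ be the sum of the signs. This is a relative Euler number, so it does not depend on the perturbation.

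Both $c$ and $\omega$ add under concatenation of families, and both change sign when $B$ is reversed. We make concatenations smooth by parametrizing them to be stationary near the junctions.

**Lemma 4.1.** *Let $F$ be a family over a surface $B$ whose restriction $\partial F$ to $\partial B$ is admissible. Then $c(\partial F)=\omega(\partial F)$.*

*Proof.* *Step 1: general position along the fixed set.* Choose a smooth function $\beta:B\to[0,1]$ vanishing exactly on $\partial B$. Multiply $F$ on the left by $e^{\mathbf i\beta\alpha}\in T^n$, for a generic $\alpha\in\mathbb R^n$. Then $1$ is a regular value of $F^0$. So $S=(F^0)^{-1}(1)$ is a compact oriented surface, and $\partial S$ is the set $Z^0$ of $\partial F$.

Next choose a small generic complex matrix $H$. Add $\beta Hw$ to the $w$-coordinates of $F(b,g)$, where $w$ denotes the $w$-coordinates of $g$, and rescale each quaternion to length one. This is equivariant, preserves $F^0$, and replaces $J$ by $J+\beta H$.

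By Sard's theorem, $J|_S$ is now transverse to each manifold of matrices of fixed rank. Hence $D|_S$ has finitely many zeros $p_1,\dots,p_k$. They are nondegenerate, and $J$ has corank one at each. If $\varepsilon_i$ is the sign of $p_i$, the argument principle gives
$$\omega(\partial F)=\sum_i\varepsilon_i.$$

*Step 2: the zero set near $S$.* Near a point of $S$ other than the $p_i$, the map $F$ is a submersion and its zero set is $S$.

Near $p_i$, split the target as the sum of $\mathbb R^n\oplus\operatorname{im}J(p_i)$ and a complex line. Write $F=(F',F'')$ accordingly. Then $F'$ is a submersion. So $\{F'=0\}$ is locally an invariant 4-manifold with fixed set $S$. Choose equivariant coordinates $(y,v)\in S\times\mathbb C$ on it. By equivariance,
$$F''(y,v)=v\,h(y,|v|),$$
where $h(y,\rho)=F''(y,\rho)/\rho$ extends smoothly across $\rho=0$.

Choose a smooth frame of $\mathbb C^n$ whose first vector is the $v$-direction. In this frame $J(y)$ is block triangular, and its diagonal blocks are $h(y,0)$ and an invertible matrix. So $h(\cdot,0)$ has a nondegenerate zero of sign $\varepsilon_i$ at $p_i$.

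By the implicit function theorem, the free zeros near $p_i$ form a punctured disc $\{y=y(|v|),\ v\neq 0\}$, and they are cut out transversely. Along this disc $dF''=v\,dh$. All the splittings of the $w$-spaces used above are complex. Hence the preimage orientation of the disc is $\varepsilon_i$ times the orientation of the $v$-plane.

*Step 3: counting boundary orbits.* Perturb $F$ equivariantly, away from the fixed set, so that it is transverse to $1$ on the whole free part. Remove a small punctured disc at each $p_i$ from the free zero set. What remains is a compact oriented surface with a free circle action, so the signs of its boundary orbits sum to zero.

The orbits over $\partial B$ contribute $c(\partial F)$. The orbit near $p_i$ contributes $-\varepsilon_i$. Therefore $c(\partial F)=\sum_i\varepsilon_i=\omega(\partial F)$. ∎

In particular, $\omega-c$ takes the same value on equivariantly homotopic admissible families over a circle. We now compute it for families defined by words.

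Let $r_1,\dots,r_n$ be words in $x_1,\dots,x_n$, not necessarily reduced. Write a letter $\ell$, meaning an occurrence in one of these words, as $x_{i(\ell)}^{e(\ell)}$ with $e(\ell)=\pm1$. Assign to each letter a smooth loop $\psi_\ell:S^1\to\mathbb R/2\pi\mathbb Z$, and let $d_\ell$ be its degree. Define a family over $S^1$ by
$$F_k(s,g)=\prod_{\ell\in r_k}\big(R_{\psi_\ell(s)}\,g_{i(\ell)}\big)^{e(\ell)} .$$
Define matrices by $A_{ki}=\sum e(\ell)$ and $E_{ki}=\sum e(\ell)d_\ell$. Both sums run over the letters of $r_k$ with $i(\ell)=i$.

**Lemma 4.2.** *If this family is admissible, then*
$$\omega(F)-c(F)=\frac{d}{d\tau}\Big|_{\tau=0}\det(A+\tau E).$$

*Proof.* Choose distinct points $p_\ell\in T$, one for each letter, and disjoint $\epsilon$-balls $B_\ell\subset G$ centred at them. Let $\chi:[0,\pi]\to[0,\pi]$ be smooth and nondecreasing, with $\chi(t)=t$ near $0$ and $\chi(t)=\pi$ for $t\ge\epsilon/2$. For unit pure quaternions $v$ and $0\le t\le\pi$, put
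$$\kappa(-e^{tv})=-e^{\chi(t)v},\qquad \kappa_\ell(g)=\kappa(-p_\ell^{-1}g).$$

Each $\kappa_\ell$ is smooth, equivariant, and equivariantly homotopic to the identity. It equals $1$ outside $B_\ell$, and it takes the value $-1$ only at $p_\ell$. Near $p_\ell$ it is left multiplication by an element of $T$.

Since $-1$ is joined to $1$ in $T$, the family $F$ is equivariantly homotopic to the family
$$\widehat F_k(s,g)=-\prod_{\ell\in r_k}\big(R_{\psi_\ell(s)}\,\kappa_\ell(g_{i(\ell)})\big)^{e(\ell)} .$$

Call $\ell$ *active* at $g$ if $g_{i(\ell)}\in B_\ell$. Each of the $n$ generators has at most one active letter, because the balls are disjoint. At a zero of $\widehat F$, each of the $n$ words has at least one active letter.

So at a zero, each $r_k$ has exactly one active letter $\ell_k$. The map $\nu:k\mapsto i(\ell_k)$ is a permutation, and $g_{\nu(k)}=p_{\ell_k}$. Conversely, every such choice of letters gives a circle $S^1\times\{g\}$ of zeros.

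This circle lies in the fixed set and is cut out transversely. Its orientation is $\operatorname{sgn}(\nu)\prod_ke(\ell_k)$ times that of $S^1$. Inversion sends $z+w\mathbf j$ to $\bar z-w\mathbf j$, so along the circle $D$ is a nonzero constant times $\prod_ke^{\mathbf i\psi_{\ell_k}(s)}$.

Thus $\widehat F$ is admissible, $c(\widehat F)=0$, and
$$\omega(\widehat F)=\sum_{(\ell_1,\dots,\ell_n)}\operatorname{sgn}(\nu)\Big(\prod_ke(\ell_k)\Big)\sum_kd_{\ell_k}.$$
This is the coefficient of $\tau$ in the expansion of $\det(A+\tau E)$. Lemma 4.1, applied to the homotopy, completes the proof. ∎

## 5. An integer invariant

Let $C=\langle a\mid a^q\rangle$ with $q\ge2$, and put $\theta=2\pi/q$. Call a presentation $P$ over $C$ *$C$-trivial* if it has $n$ generators and $n$ relators, for some $n$, and $C\to\pi(P)$ is an isomorphism. The moves preserve this property.

Such a presentation determines a retraction $\varepsilon:C*F_n\to C$. Its kernel $N$ is the normal closure of the relators. The group $N$ is free on the elements
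$$x_{i,j}=a^j\,x_i\varepsilon(x_i)^{-1}\,a^{-j},\qquad 1\le i\le n,\quad j\in\mathbb Z/q.$$

A *lift* of $P$ is a tuple of words $\tilde r_1,\dots,\tilde r_n$ in symbols $x_{i,j}$ with $j\in\mathbb Z$, such that $\tilde r_k$ represents $r_k$ when $j$ is reduced modulo $q$. For a lift, put
$$A(t)_{ki}=\sum_j(\text{exponent sum of }x_{i,j}\text{ in }\tilde r_k)\,t^j,\qquad \Delta(t)=\det A(t).$$
The lift is *monomial* if $\Delta(t)=\delta t^b$, with $\delta=\pm1$ and $b\in\mathbb Z$.

A lift defines a family $F$ over $[0,\theta]$. Its component $F_k(\varphi,g)$ is the value of $\tilde r_k$ under the substitution
$$x_{i,j}\mapsto R_{j\varphi}(g_i).$$

**Lemma 5.1.** *For a monomial lift, $F$ is admissible and $\omega(F)=\delta b/q$.*

*Proof.* For every $\varphi$, the map $F^0$ is the automorphism of $T^n$ with matrix $A(1)$, whose determinant is $\delta$. So $Z^0=[0,\theta]\times\{1\}$, with orientation $\delta$. Along it $J=A(e^{\mathbf i\varphi})$, so $D=\delta e^{\mathbf ib\varphi}$. This gives conditions 1 and 2 and the value of $\omega$.

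For $\varphi=0$ or $\varphi=\theta$, the substitution depends only on $j$ modulo $q$, and so it defines a homomorphism $N\to G$. At a zero of $F$, this homomorphism kills every $a^jr_ka^{-j}$. These elements normally generate $N$, so $g=1$. This gives condition 3. ∎

If $P$ has a monomial lift, define
$$\lambda(P)=\delta\,c(F)\in\mathbb Z .$$

**Proposition 5.2.** *The integer $\lambda(P)$ does not depend on the monomial lift.*

*Proof.* Take two monomial lifts, and mark the data of the second with primes. Inserting cancelling pairs of letters into a lift changes neither $F$ nor $A(t)$.

If $u$ and $u'$ are freely equal words, then $uu'^{-1}u'$ is obtained from each of them by such insertions. So we may assume that the two lifts agree letter by letter modulo $q$. A letter $\ell$ then has second index $j_\ell$ in the first lift and $j'_\ell$ in the second, with $j_\ell\equiv j'_\ell\pmod q$. In particular $A(1)=A'(1)$ and $\delta=\delta'$.

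Follow $F$ by the reverse of $F'$. The result is an admissible loop of the kind considered in Lemma 4.2, with $d_\ell=(j_\ell-j'_\ell)/q$. Its matrices are $A(1)$ and
$$E=\frac1q\,\frac{d}{dt}\Big|_{t=1}\big(A(t)-A'(t)\big).$$
By Lemma 4.2 and the chain rule,
$$\big(\omega(F)-\omega(F')\big)-\big(c(F)-c(F')\big)=\frac1q\,\frac{d}{dt}\Big|_{t=1}\big(\Delta(t)-\Delta'(t)\big)=\frac{\delta(b-b')}{q}.$$
By Lemma 5.1, the right side equals $\omega(F)-\omega(F')$. Hence $c(F)=c(F')$. ∎

**Proposition 5.3.** *If $P$ and $P'$ are equivalent $C$-trivial presentations and both have monomial lifts, then $\lambda(P)=\lambda(P')$.*

*Proof.* In a sequence of moves we can perform all stabilizations first and all destabilizations last. So some stabilizations of $P$ and $P'$ are related by (M1) and (M2). By Proposition 5.2, it suffices to show that stabilization, (M1) and (M2) each carry a monomial lift to a monomial lift with the same value of $\delta c$.

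*Stabilization.* This replaces $F$ by $F\times\mathrm{id}_G$. It changes neither $\Delta$ nor $c$.

*Permuting, inverting or multiplying relators.* Perform the same operation on the lift. This composes $F$ with an equivariant diffeomorphism of $M$ fixing $1$. The degree of that diffeomorphism is, respectively, the sign of the permutation, $-1$, or $+1$. Both $\Delta$ and $c$ are multiplied by this degree.

*Conjugating a relator.* Write the conjugator of $r_k$ as $ua^j$ with $u\in N$, and choose a lift $\tilde u$ of $u$. Add $j$ to all second indices in $\tilde r_k$, and then conjugate by $\tilde u$. This multiplies $\Delta$ by $t^j$. It replaces $F_k$ by
$$\tilde u(\varphi,g)\,R_{j\varphi}\big(F_k(\varphi,g)\big)\,\tilde u(\varphi,g)^{-1}.$$
This is a rotation of the target about $1$, depending equivariantly on the point of the domain. Applied to a transverse perturbation of $F$, it preserves the zeros and their signs. So $c$ is unchanged.

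*Changing generators.* In terms of the old and new bases of $N$, a move (M2) has one of the following forms:

- the identity, when $x_i$ is multiplied by an element of $C$;
- a permutation of the first indices;
- $x_{i,0}\mapsto x_{i,0}\,x_{i',j}$, with $i'\ne i$;
- $x_{i,0}\mapsto x_{i,j}^{-1}$.

The last two formulas extend to all $x_{i,l}$ by shifting the second index. Use the same formulas on the lift. The last three cases precompose $F$ with, respectively, a permutation of coordinates, the map $g_i\mapsto g_iR_{j\varphi}(g_{i'})$, or the map $g_i\mapsto R_{j\varphi}(g_i)^{-1}$. They multiply $c$ by the sign of the permutation, $+1$, or $-1$. They multiply $\Delta$ by the sign of the permutation, $+1$, or $-t^j$. In every case $\delta c$ is unchanged. ∎

## 6. Proof of Theorem A and Corollary D

Take $q=3$, so that $\theta=2\pi/3$. Put $x_j=a^jxa^{-j}$ and
$$P_m=\langle C,x\mid\sigma^m(x)\rangle=P(L_m).$$

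### The inclusions are simple homotopy equivalences

**Lemma 6.1.** *The group (1) is trivial.*

*Proof.* The relations give
$$x^y=xz,\quad x^z=xy^{-1},\quad z^x=zy,\quad y^x=yz^{-1},\quad z^y=zx^{-1},\quad yz=zyx.$$
We conjugate $x$ by each side of the last equation, which is an instance of the Hall–Witt identity:
$$x^{yz}=(xz)^z=xy^{-1}z,\qquad x^{zyx}=(xzy^{-1})^x=xzyzy^{-1}.$$
Equating these gives $z^y=zyz$. Since $z^y=zx^{-1}$, we get $xyz=1$.

On the other hand $xzy=zx$, so $xyz=xzyx=zx^2$. Thus $z=x^{-2}$, and $y=[z,x]=1$. Then $x=z=1$ as well. ∎

Let $u$ be an element of any group containing an element $a$ with $a^3=1$. If $u=[aua^{-1},a^2ua^{-2}]$, then $u$, $aua^{-1}$ and $a^2ua^{-2}$ satisfy the relations (1), so $u=1$. Taking $u=\sigma^{m-1}(x)$ shows that $\sigma^m(x)=1$ implies $\sigma^{m-1}(x)=1$. By induction, every $P_m$ is $C$-trivial, with $\varepsilon(x)=1$.

Hence $K_0\subset L_m$ induces an isomorphism of fundamental groups. Since $\sigma^m(x)\equiv x\pmod{[N,N]}$, the cellular chain complex of the pair of universal covers is
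$$\mathbb Z[C]\xrightarrow{\ 1\ }\mathbb Z[C].$$
So the inclusion is a homotopy equivalence with zero Whitehead torsion.

### The invariant of $P_1$

Use the lift $x_0[x_1,x_2]^{-1}$. It has $\Delta=1$, and its family is
$$f_\varphi(g)=g\,[R_\varphi g,\,R_{2\varphi}g]^{-1}.$$

**Lemma 6.2.** *For $0\le\varphi\le2\pi/3$, this family has exactly one free orbit of zeros, and that orbit is transverse. Hence $\lambda(P_1)=\pm1$.*

*Proof.* Write $g\in G\setminus T$ as $g=\xi+\sqrt{1-\xi^2}\,v$, with $v$ a unit pure quaternion. Let $\eta$ be the $\mathbf i$-component of $v$. Then $(\xi,\eta)\in(-1,1)^2$ are coordinates on the orbit space.

Put $g_j=R_{j\varphi}g$ and $v_j=R_{j\varphi}v$. Let $p=v_0\cdot v_1=v_1\cdot v_2$ and $p'=v_0\cdot v_2$. Then
$$1-p=(1-\eta^2)(1-\cos\varphi),\qquad 1-p'=2(1+\cos\varphi)(1-p). \tag{2}$$

*Necessary conditions.* Put $\gamma=[g_1,g_2]$. The equation to be solved is $g_0=\gamma$. We have
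$$|\gamma-1|=|g_1g_2-g_2g_1|=2(1-\xi^2)\,|v_1\times v_2|,$$
and therefore $\operatorname{Re}\gamma=1-2(1-\xi^2)^2(1-p^2)$. Also, $g_1\gamma$ is conjugate to $g_1$, and $\gamma g_2^{-1}$ is conjugate to $g_2^{-1}$. So both have real part $\xi$.

The vanishing of the real parts of $g_0-\gamma$, $\ g_1(g_0-\gamma)$ and $(g_0-\gamma)g_2^{-1}$ is thus expressed by
$$\xi=1-2(1-\xi^2)^2(1-p^2),\qquad \xi^2-(1-\xi^2)p=\xi,\qquad \xi^2+(1-\xi^2)p'=\xi. \tag{3}$$
The last two equations give $p=-\xi/(1+\xi)$ and $p'=-p$. The first then becomes
$$(1-\xi)(1+2\xi-4\xi^2)=0. \tag{4}$$
So $\xi=(1\mp\sqrt5)/4$ and $p=\pm1/\sqrt5$.

By (2), $\cos\varphi=(-1\pm\sqrt5)/4$. The corresponding angles in $[0,\pi]$ are $2\pi/5$ and $4\pi/5$, and only the first lies in $[0,2\pi/3]$. Using (2) again, the solutions of (3) in our range are exactly
$$\varphi=\frac{2\pi}5,\qquad \xi=\frac{1-\sqrt5}4,\qquad \eta=\pm\frac1{\sqrt5}. \tag{5}$$

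*Existence and uniqueness.* At both points (5), the equations (3) say that the unit quaternions $g_0$ and $\gamma$ have the same inner products with $1$, $v_1$ and $v_2$. The vectors $v_1,v_2$ are independent, since $|p|<1$. So the components of $g_0$ and $\gamma$ along $v_1\times v_2$ agree up to sign.

The component of $\gamma$ is the same at both points, because $\xi$ and $p$ determine the pair $(g_1,g_2)$ up to conjugacy. The component of $g_0$ is a positive multiple of $\det(v_0,v_1,v_2)$. This determinant is nonzero, since the $v_j$ are three distinct points of a circle whose plane misses the origin. It changes sign with $\eta$. Hence $g_0=\gamma$ at exactly one of the two points.

*Transversality.* By (2), the functions $(\xi,p,p')$ are local coordinates on $(\xi,\eta,\varphi)$-space near (5). In these coordinates the system (3) is nondegenerate. Indeed, its last two equations solve for $p$ and $p'$ with nonzero coefficients, and the roots of (4) are simple.

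At the zero, a tangent vector killed by the derivative of the family is also killed by the derivative of $g_0-\gamma$. It is therefore killed by the derivatives of the three equations (3), and so it is tangent to the orbit. Thus the derivative of the family has rank 3. ∎

### The invariant of $P_m$

Iterating the lift of $\sigma(x)$ gives a lift of $P_m$ with $\Delta=1$. Its family is the $m$-fold composite $f_\varphi^m$. For $m=0$ this is the identity, so $\lambda(P_0)=0$.

For $m\ge1$, consider the maps
$$f_{\varphi_1}\circ\cdots\circ f_{\varphi_m},\qquad(\varphi_1,\dots,\varphi_m)\in[0,\theta]^m.$$
Each restricts to the identity on $T$ and has derivative the identity at $1$. At each vertex of the cube the only zero is $1$, since $f_0=\mathrm{id}$ and $f_\theta^{-1}(1)=\{1\}$.

Compare the diagonal of the cube with the edge path that raises $\varphi_1$, then $\varphi_2$, and so on. Together the two paths bound a map of a disc into the cube, and $\omega=0$ on both. By Lemma 4.1 they have the same count $c$.

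On the $k$th edge the family is $f_\theta^{k-1}\circ f_\varphi$. This has the same zeros as $f_\varphi$, with the same signs. Therefore
$$\lambda(P_m)=m\,\lambda(P_1)=\pm m,$$
with a sign independent of $m$.

By Proposition 5.3, the $P_m$ are pairwise inequivalent. By Lemma 2.1, no two of the $L_m$ are related by a 3-deformation rel $K_0$. Finally, $L_0$ collapses to $K_0$. This proves Theorem A. ∎

*Proof of Corollary D.* The manifold $V$ is orientable. Attach an orientable 1-handle to the top of $V\times[0,1]$. The new upper boundary has fundamental group $C*\langle x\rangle$. Attach a 2-handle along an embedded circle representing $\sigma^m(x)$, with any framing, and call the result $W_m$.

The computation after Lemma 6.1 shows that $V\subset W_m$ is a simple homotopy equivalence. The dual handles have index at least 4, so the inclusion of the other end is an isomorphism on $\pi_1$. By duality, $W_m$ is an $h$-cobordism. By the $s$-cobordism theorem, $W_m\cong V\times[0,1]$ rel $V\times0$.

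Isotopies, handle slides, and births and deaths of $(1,2)$-pairs change the associated presentation over $C$ by moves (M1)–(M3). The presentation associated with $W_m$ is $P_m$, so these decompositions are pairwise inequivalent. ∎
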